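\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title{On Landau's exponent for Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the coefficients $a(n)$ of an Artin $L$-function of any degree $d\geq 2$ which is holomorphic away from $s=1$, and prove that
\[
\sum_{n\leq x}a(n)-\textrm{main term}\ll x^{\frac{d-1}{d+1}-\delta}
\]
with $\delta>0$ depending only on $d$. This improves Landau's exponent without assuming that the $L$-function factorizes or is induced from a character. We also obtain power savings for the sums of $a(n)$ twisted by fractional powers of any polynomial size and, when all Dirichlet twists are entire, by arbitrary real polynomials.
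\end{abstract}

\section{Introduction}

One of the oldest applications of a functional equation is to the summatory function of the coefficients. Let $L(s)=\sum a(n)n^{-s}$ be an $L$-function of degree $d\geq 2$, holomorphic apart from a possible pole at $s=1$, with $a(n)\ll n^{\varepsilon}$. The problem is to bound
\begin{equation}\label{delta}
\Delta(x)=\sum_{n\leq x}a(n)-\mathop{\rm Res}_{s=1}\frac{L(s)x^{s}}{s}.
\end{equation}
In 1915 Landau \cite{Landau} proved a general theorem which gives
\begin{equation}\label{landau}
\Delta(x)\ll x^{\frac{d-1}{d+1}+\varepsilon}.
\end{equation}
His method was developed by Chandrasekharan and Narasimhan \cite{CN}, and made uniform in the conductor by Friedlander and Iwaniec \cite{FI}. The true exponent is expected to be $(d-1)/(2d)$.

The exponent in \eqref{landau} has been lowered in two kinds of situations. In the first the coefficients count lattice points. This line begins with van der Corput's work \cite{vdC} of 1922 on the divisor problem; see \cite{LY} and \cite{CGZZ} for recent work in degree two, and Nowak \cite{Nowak} for Dedekind zeta-functions. In the second $L(s)$ is a product of $L$-functions of smaller degree, as in \cite{FI}, \cite{HLW} and Huang's work \cite{Huang} on the Rankin--Selberg problem. For an $L$-function of neither kind, the improvements that we know of in the literature concern only the factor $x^{\varepsilon}$. We refer to Hafner and Ivi\'{c} \cite{HI}, Wu \cite{Wu} and Tang and Wu \cite{TW} for holomorphic cusp forms and their symmetric powers.

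The obstacle is the exponential sum
\begin{equation}\label{twist}
\sum_{n\leq N}a(n)e(\xi n^{\beta}),\qquad e(u)=\exp(2\pi iu),
\end{equation}
which the functional equation produces with $\beta=1/d$. To improve \eqref{landau} one needs cancellation in it when the phase is of size $N^{2/(d-1)}$. For $d=2$ this size is $N^{2}$, whereas Jutila's method \cite{Jutila} for cusp forms stops at $N^{3/2}$, and that of Holowinsky, Munshi and Qi \cite{HMQ} at $N^{1.636\ldots}$.

In this paper we remove the obstacle for Artin $L$-functions of every degree. Throughout, $\rho$ is a continuous representation of $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})$ on $\mathbb{C}^{d}$, and from now on $a(n)$ denotes the $n$th coefficient of $L(s,\rho)$. Other base fields are included by inducing to $\mathbb{Q}$.

\begin{thm}[Main theorem]\label{thm1}
For every $d\geq 2$ there is a $\delta=\delta(d)>0$ with the following property. If $\rho$ has dimension $d$ and $L(s,\rho)$ is holomorphic for $s\neq 1$, then for $x\geq 1$
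\[
\sum_{n\leq x}a(n)=\mathop{\rm Res}_{s=1}\frac{L(s,\rho)x^{s}}{s}+\mathcal{O}_{\rho}\left(x^{\frac{d-1}{d+1}-\delta}\right).
\]
\end{thm}

The holomorphy, which Artin's conjecture predicts for all $\rho$, is the hypothesis already needed for \eqref{landau}. It is known in the following cases, where the $L$-function is neither a Hecke $L$-function nor a product of such.

\begin{cor}\label{cor2}
Let $f$ be a newform of weight one and of icosahedral type, let $m\in\{1,2,3\}$, and let $a_{m}(n)$ be the coefficients of $L(s,\sym^{m}f)$. Then, with an absolute constant $\delta>0$,
\[
\sum_{n\leq x}a_{m}(n)\ll_{f}x^{\frac{m}{m+2}-\delta}.
\]
\end{cor}

\begin{rem}
The Lindel\"{o}f hypothesis gives $\Delta(x)\ll x^{1/2+\varepsilon}$, so for $d\leq 3$ Theorem \ref{thm1} is stronger than this conditional bound. The number $\delta(d)$ is effectively computable, but it is very small and we make no attempt to optimize it. For Dedekind zeta-functions and for the products mentioned above, the special methods give better exponents than ours.
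\end{rem}

By Brauer's theorem $L(s,\rho)$ is a quotient of products of Hecke $L$-functions. This gives no power saving in \eqref{delta} directly, since the zeros of the denominator intervene. Our point is that the division can be carried out after passing to the dual sum \eqref{twist}. There the phase is far from multiplicative, so that bilinear forms are small, and no information on zeros is required. In fact the resulting estimate needs no hypothesis on $\rho$.

\begin{thm}\label{thm3}
Let $\beta>0$ be non-integral and $0<\eta<1$. There is a $\delta=\delta(d,\beta,\eta)>0$ such that for every $\rho$ of dimension $d$
\[
\sum_{n\leq N}a(n)e(\xi n^{\beta})\ll_{\rho,\beta,\eta}N^{1-\delta},
\]
uniformly for $N\geq 1$ and real $\xi$ with $N^{\eta}\leq|\xi|N^{\beta}\leq N^{1/\eta}$.
\end{thm}

The same proof covers polynomial phases.

\begin{thm}\label{thm4}
Let $k\geq 1$, and suppose that $L(s,\rho\otimes\chi)$ is entire for every primitive Dirichlet character $\chi$, the trivial one included. There is a $\delta=\delta(d,k)>0$ such that
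\[
\sum_{n\leq x}a(n)e(P(n))\ll_{\rho,k}x^{1-\delta},
\]
uniformly for all real polynomials $P$ of degree at most $k$.
\end{thm}

The hypothesis holds whenever $\rho$ corresponds to a cusp form on $GL(d)$ with $d\geq 2$. For general cusp forms such a bound is classical when $(d,k)=(2,1)$, and it was proved by Pitt \cite{Pitt} for $(d,k)=(2,2)$ and by Miller \cite{Miller} for $(d,k)=(3,1)$. For $k=1$ and arbitrary $d$, Jiang, L\"{u} and Wang \cite{JLW} save a logarithm.

The tools of the proof are classical. The splitting into linear and bilinear sums is Vinogradov's, and the identity \eqref{vaughan} below is the analogue of Vaughan's identity for the M\"{o}bius function. The closest earlier uses of these tools known to us concern primes in Chebotarev classes. There the passage to exponential sums over ideals was made by Kane \cite{Kane} for linear phases and by Akbal and G\"{u}lo\u{g}lu \cite{AG} for fractional powers.

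Our argument depends on the finiteness of the image of $\rho$, and it gives nothing for the non-dihedral forms of higher weight. In particular we do not prove the following special case of the expected bound.

\begin{conj}
The normalized Hecke eigenvalues $\lambda(n)$ of any holomorphic newform of weight at least two satisfy $\sum_{n\leq x}\lambda(n)\ll x^{1/3-\delta}$ for some $\delta>0$.
\end{conj}

\section{Notation and auxiliary lemmas}

\subsection{The Artin $L$-functions}

We recall the facts we use; see \cite{IK}, Section 5.13, and \cite{Lang}. Each Euler factor of $L(s,\rho)$ is a product of at most $d$ factors $(1-\omega p^{-s})^{-1}$ with $|\omega|=1$. Hence $a(n)$ is multiplicative and $a(n)\ll n^{\varepsilon}$. If $Q$ is the conductor of $\rho$, then for certain $\kappa_{j}\in\{0,1\}$ the function
\[
\Lambda(s,\rho)=(Q\pi^{-d})^{s/2}\prod_{j=1}^{d}\Gamma\left(\frac{s+\kappa_{j}}{2}\right)L(s,\rho)
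\]
is meromorphic of finite order and satisfies $\Lambda(s,\rho)=W\Lambda(1-s,\overline{\rho})$ with $|W|=1$.

Let $K$ be a number field of degree $D$, and let $\psi$ be a character of its narrow ray class group modulo $\mathfrak{f}$. We call
\begin{equation}\label{hecke}
g(n)=\sum_{\substack{\Nm\mathfrak{a}=n\\ (\mathfrak{a},\mathfrak{f})=1}}\psi(\mathfrak{a})
\end{equation}
a \textit{Hecke sequence of degree $D$}. Dirichlet convolution is denoted by $*$, and $g^{-1}$ is the inverse of $g$ under it. The Euler product shows that $g(n)$ and $g^{-1}(n)$ are both $\ll n^{\varepsilon}$.

We need Brauer's theorem with bounds that depend only on the dimension.

\begin{lem}\label{brauer}
There is a number $C(d)$ such that for every $\rho$ of dimension $d$
\[
a=g_{1}^{\pm1}*\cdots*g_{r}^{\pm1},
\]
where $r\leq C(d)$ and the $g_{j}$ are Hecke sequences of degree at most $C(d)$.
\end{lem}

\begin{proof}
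Let $G$ be the image of $\rho$ and $\chi$ its character. By Jordan's theorem (\cite{Isaacs}, Theorem 14.12) $G$ has an abelian normal subgroup $A$ whose index is bounded in terms of $d$. Brauer's induction theorem for $G/A$ gives
\[
1=\sum_{i}n_{i}\Ind_{H_{i}}^{G}\phi_{i},
\]
where $n_{i}\in\mathbb{Z}$, the subgroups $H_{i}$ contain $A$, the quotients $H_{i}/A$ are nilpotent and the characters $\phi_{i}$ are linear. Only finitely many groups can occur as $G/A$, so we may take $\sum|n_{i}|\ll_{d}1$. Multiplying by $\chi$ we get
\[
\chi=\sum_{i}n_{i}\Ind_{H_{i}}^{G}(\phi_{i}\,\chi|_{H_{i}}).
\]
Since $A$ is abelian and $H_{i}/A$ is nilpotent, every irreducible character of $H_{i}$ is induced from a linear character of a subgroup containing $A$ (\cite{Isaacs}, Theorem 6.22). So $\chi$ is a sum, with signs, of at most $d\sum|n_{i}|$ characters induced from linear characters of subgroups of index at most $[G:A]$. The lemma follows from the invariance of Artin $L$-functions under induction and the reciprocity law.
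\end{proof}

The ideals in \eqref{hecke} are described by lattice points in $K_{\mathbb{R}}=K\otimes\mathbb{R}\cong\mathbb{R}^{D}$, on which $\Nm$ is a form of degree $D$. Fix a narrow ray class modulo $\mathfrak{f}$ and an integral ideal $\mathfrak{b}$ in the inverse class, and put $B=\Nm\mathfrak{b}$. By \cite{Lang}, Chapter VI, \S3, there are a coset $\mathcal{L}$ of the lattice $\mathfrak{b}\mathfrak{f}$, an integer $w\geq1$ and a bounded set $\mathcal{D}\subset K_{\mathbb{R}}$, on which $\Nm$ is positive, such that for every function $\phi$
\begin{equation}\label{lattice}
\sum_{\substack{\mathfrak{a}\ \textrm{in the class}\\ \Nm\mathfrak{a}\leq N}}\phi(\Nm\mathfrak{a})
=\frac{1}{w}\sum_{z\in\mathcal{L}\cap X\mathcal{D}}\phi\left(\frac{\Nm z}{B}\right),\qquad X=(BN)^{1/D}.
\end{equation}
The boundary of $\mathcal{D}$ is $(D-1)$-Lipschitz parametrizable. Hence, for $1\leq M\leq X$, only $\mathcal{O}(MX^{D-1})$ points of $\mathcal{L}$ lie within distance $\mathcal{O}(M)$ of the boundary of $X\mathcal{D}$.

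As to general notation, $\|u\|$ is the distance from $u$ to the nearest integer, $m\sim M$ means that $m\in(M,2M]$, and estimates involving $\varepsilon$ are asserted for every $\varepsilon>0$. Implied constants may depend on $\varepsilon$, on the fixed parameters $\beta,\eta,k$ and on the fixed sequences under discussion. The dependence of the \textit{exponents} will always be stated.

\subsection{The analytic lemmas}

The functional equation enters through a truncated Voronoi formula.

\begin{lem}[Friedlander--Iwaniec]\label{voronoi}
Let $d\geq2$ and let $L(s,\rho)$ be holomorphic for $s\neq1$. There are constants $c_{\pm}$ depending on $\rho$ such that for $1\leq Y\leq x$
\[
\Delta(x)=x^{\frac{d-1}{2d}}\sum_{\pm}c_{\pm}\sum_{n\leq Y}\overline{a(n)}\,n^{-\frac{d+1}{2d}}\,e\left(\pm d\left(\frac{nx}{Q}\right)^{1/d}\right)
+\mathcal{O}\left(x^{\frac{d-1}{d}+\varepsilon}Y^{-\frac{1}{d}}\right).
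\]
\end{lem}
This is Theorem 1.2 of \cite{FI}, with the cosine written in terms of exponentials.

Next we put van der Corput's derivative tests into a convenient form.

\begin{lem}\label{corput}
For every $0<\eta<1$ there is a $\delta=\delta(\eta)>0$ with the following property. Let $M\geq2$ and $M^{\eta}\leq Z\leq M^{1/\eta}$, and let $\nu\geq2$ be the least integer with $Z\leq M^{\nu-1/2}$. If $f$ is real and smooth on an interval $I$ of length $M$, and
\[
ZM^{-\nu-\delta}\leq|f^{(\nu)}(u)|\leq ZM^{-\nu+\delta}\qquad(u\in I),
\]
then $\sum_{m\in I}e(f(m))\ll M^{1-\delta}$.
\end{lem}

\begin{proof}
Put $R=2^{\nu-1}$. If $\lambda\leq|f^{(\nu)}|\leq h\lambda$ on $I$, then by \cite{Titchmarsh}, Theorems 5.9, 5.11 and 5.13, the sum is
\[
\ll h^{2/R}M\lambda^{1/(2R-2)}+M^{1-2/R}\lambda^{-1/(2R-2)}.
\]
Take $\lambda=ZM^{-\nu-\delta}$ and $h=M^{2\delta}$. For $\nu=2$ the bound is $\ll M^{2\delta}(M^{3/4}+M^{1-\eta/2})$. For $\nu\geq3$ we have $M^{-3/2}<ZM^{-\nu}\leq M^{-1/2}$, and the bound is $\ll M^{1+2\delta-1/(4R)}$. Since $\nu\leq2+1/\eta$, any sufficiently small $\delta$ will do.
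\end{proof}

For polynomial phases we use Weyl's method.

\begin{lem}[Weyl]\label{weyl}
Let $k\geq1$, let $f(u)=\gamma u^{k}+\cdots$ be a real polynomial of degree at most $k$, and let $I$ be an interval of length $M\geq1$. Put $E=M^{-1}\sum_{m\in I}e(f(m))$. Then
\begin{align}
|E|^{2^{k}}&\leq M^{-k}\sum_{|h_{1}|,\ldots,|h_{k}|\leq M}\omega(\mathbf{h})\,e(k!\gamma h_{1}\cdots h_{k}),\label{w1}\\
|E|^{2^{k-1}}&\ll M^{-k}\sum_{|h_{1}|,\ldots,|h_{k-1}|\leq M}\min\left(M,\|k!\gamma h_{1}\cdots h_{k-1}\|^{-1}\right),\label{w2}
\end{align}
where the weights $0\leq\omega(\mathbf{h})\ll1$ do not depend on $f$. If $|\gamma-b/q|\leq q^{-2}$ with $(b,q)=1$, then for $H\geq1$
\begin{equation}\label{w3}
\sum_{1\leq j\leq H}\min\left(M,\|j\gamma\|^{-1}\right)\ll\left(\frac{H}{q}+1\right)(M+q\log2q),
\end{equation}
and
\begin{equation}\label{w4}
|E|^{2^{k-1}}\ll M^{\varepsilon}\left(q^{-1}+M^{-1}+qM^{-k}\right).
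\end{equation}
\end{lem}
See \cite{Vaughan}, Lemmas 2.2--2.4 and their proofs. The first two inequalities result from differencing $k$ and $k-1$ times, respectively.

\section{Proofs of the results}

\subsection{Theorem \ref{thm1}}

We treat fractional powers and polynomials together. Fix $\beta>0$. For $N\geq1$ and $0<\eta<1$ we define a set $\mathcal{F}(N,\eta)$ of real phases as follows.
\begin{itemize}
\item If $\beta$ is not an integer, it consists of the functions $F(u)=\xi u^{\beta}$ with $N^{\eta}\leq|\xi|N^{\beta}\leq N^{1/\eta}$.
\item If $\beta$ is an integer, it consists of the polynomials $F(u)=\alpha u^{\beta}+\cdots$ of degree $\beta$ such that $\|q\alpha\|>N^{\eta-\beta}$ for all integers $1\leq q\leq N^{\eta}$.
\end{itemize}
In the second case, Dirichlet's approximation theorem provides for each integer $c\geq1$ a reduced fraction $b/q$ with $q\leq N^{\beta-\eta}$ and $|qc\alpha-b|\leq N^{\eta-\beta}$. Thus
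\begin{equation}\label{dirichlet}
|c\alpha-b/q|\leq q^{-2},\qquad N^{\eta}/c<q\leq N^{\beta-\eta}.
\end{equation}

These sets are stable under small dilations. For an integer $m$,
\begin{equation}\label{dilate}
F\in\mathcal{F}(N,\eta),\quad 1\leq m\leq N^{\eta/(2\beta+2)}\quad\Longrightarrow\quad F(m\,\cdot)\in\mathcal{F}(N/m,\eta/2).
\end{equation}
Indeed, in the first case $|\xi|N^{\beta}$ is unchanged and $N/m\geq N^{1/2}$. In the second case $m^{\beta}\leq N^{\eta/2}$, so for $q\leq(N/m)^{\eta/2}$ we have $qm^{\beta}\leq N^{\eta}$ and
\[
\|q\alpha m^{\beta}\|>N^{\eta-\beta}\geq(N/m)^{\eta/2-\beta}.
\]

Write
\[
S(g;F,N)=\sum_{n\leq N}g(n)e(F(n)).
\]
We call a sequence $g$ \textit{admissible} if $g(n)\ll n^{\varepsilon}$ and for every $0<\eta<1$ there is a $\delta(\eta)>0$ such that
\[
S(g;F,N)\ll N^{1-\delta(\eta)}\qquad\textrm{for all }N\geq1,\ F\in\mathcal{F}(N,\eta).
\]
The function $\delta(\cdot)$ is then called a \textit{saving} for $g$. We shall show that Hecke sequences are admissible, and that admissibility is preserved by the operations occurring in Lemma \ref{brauer}. In the proofs we may assume that $N$ is large.

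\begin{lem}\label{linear}
A Hecke sequence of degree $D$ is admissible, with a saving that depends only on $D$ and $\beta$.
\end{lem}

\begin{proof}
Let $F\in\mathcal{F}(N,\eta)$. The character in \eqref{hecke} is constant on ray classes, so by \eqref{lattice} it suffices to bound
\[
\Sigma=\sum_{z\in\mathcal{L}\cap X\mathcal{D}}e\left(F\left(\frac{\Nm z}{B}\right)\right),\qquad X^{D}=BN.
\]
For non-integral $\beta$ we extend $F$ to the real line by $F(u)=\xi|u|^{\beta}$.

Fix a positive rational integer $l\in\mathfrak{b}\mathfrak{f}$, and put $M=\lfloor X^{1-\theta}\rfloor$, where $0<\theta\leq1/2$ will be chosen in terms of $D,\beta,\eta$. Translation by $lj$ preserves $\mathcal{L}$. For $1\leq j\leq M$ it moves only $\mathcal{O}(MX^{D-1})$ points into or out of $X\mathcal{D}$. Averaging over $j$, we get
\begin{equation}\label{shift}
\Sigma=\sum_{z\in\mathcal{L}\cap X\mathcal{D}}E(z)+\mathcal{O}(X^{D-\theta}),\qquad
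E(z)=\frac{1}{M}\sum_{j=1}^{M}e(f_{z}(j)),
\end{equation}
where $f_{z}(u)=F(\Nm(z+lu)/B)$.

Suppose first that $\beta$ is an integer. Then $f_{z}$ is a polynomial of degree $k=\beta D$ with leading coefficient $c\alpha$, where $c=(l^{D}/B)^{\beta}$. This $c$ is a fixed positive integer, because $l\in\mathfrak{b}$. Choose $\theta=\eta/(2\beta)$, so that $M^{k}\asymp N^{\beta-\eta/2}$. Now \eqref{dirichlet} and \eqref{w4} give, for every $z$,
\[
|E(z)|^{2^{k-1}}\ll N^{\varepsilon}\left(N^{-\eta/2}+N^{-1/(2D)}\right).
\]
With \eqref{shift} this proves the lemma in this case.

Suppose next that $\beta$ is not an integer, and put $Z=|\xi|N^{\beta}$. Whatever the choice of $\theta$, we have $M^{\eta'}\leq Z\leq M^{1/\eta'}$ with $\eta'=\eta/(4D)$. Let $\nu$ and $\delta'=\delta(\eta')$ be as in Lemma \ref{corput}; thus $\nu\leq2+1/\eta'$.

Let $y_{1},\ldots,y_{D}$ be the images of $y\in K_{\mathbb{R}}$ under the embeddings of $K$ into $\mathbb{C}$. If $\Nm y\neq0$ and $t$ is small and real, then
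\[
|\Nm(y+t)|^{\beta}=|\Nm y|^{\beta}\prod_{i=1}^{D}(1+t/y_{i})^{\beta}.
\]
Hence
\[
\frac{d^{\nu}}{dt^{\nu}}|\Nm(y+t)|^{\beta}\Big|_{t=0}=|\Nm y|^{\beta}(\Nm y)^{-\nu}P_{\nu}(y),
\]
where
\[
P_{\nu}(y)=\nu!\sum_{\nu_{1}+\cdots+\nu_{D}=\nu}\ \prod_{i=1}^{D}\binom{\beta}{\nu_{i}}y_{i}^{\nu-\nu_{i}}.
\]
The monomials here are distinct, the binomial coefficients are non-zero, and the $y_{i}$ are linear forms which are independent over $\mathbb{C}$. So $P_{\nu}$ does not vanish identically, and $P=P_{\nu}\Nm$ is a non-zero real form on $K_{\mathbb{R}}$ of some degree $1\leq r\leq(\nu+1)D$.

Put $\tau=X^{-\theta/2}$, and call $z\in\mathcal{L}\cap X\mathcal{D}$ \textit{bad} if $|P(z/X)|\leq\tau$. In any fixed ball the set where $|P|\ll\tau$ has measure $\mathcal{O}(\tau^{1/r})$. To see this, choose $v$ with $P(v)\neq0$. On every line $y+tv$ the form is a polynomial in $t$ of degree $r$ with leading coefficient $P(v)$, so it is $\ll\tau$ only within distance $\mathcal{O}(\tau^{1/r})$ of its roots. Since $\tau\geq X^{-1}$, we have $|P(z'/X)|\ll\tau$ for all $z'$ in a lattice cell around a bad point. Therefore the number of bad points is $\mathcal{O}(X^{D}\tau^{1/r})$.

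Now suppose that $z$ is not bad, let $0\leq u\leq M$ and put $y=(z+lu)/X$. Then $y-z/X\ll\tau^{2}$, so $|P(y)|\geq\tau/2$. As $y$ is bounded, both $|\Nm y|$ and $|P_{\nu}(y)|$ are $\gg\tau$ and $\ll1$. It follows that $f_{z}$ is smooth on $[0,M]$ and
\[
|f_{z}^{(\nu)}(u)|=Z\left(\frac{l}{X}\right)^{\nu}|\Nm y|^{\beta-\nu}|P_{\nu}(y)|=ZM^{-\nu+\mathcal{O}(\theta)}.
\]
For large $N$ the constant in the exponent depends only on $D,\beta,\eta$. We choose $\theta$ so small that Lemma \ref{corput} applies, and obtain $E(z)\ll M^{-\delta'}$. Altogether, by \eqref{shift},
\[
\Sigma\ll X^{D}\left(X^{-\theta}+X^{-\theta/(2r)}+X^{-\delta'/2}\right).
\]
Since $r$ is bounded in terms of $D$ and $\eta$, the lemma follows.
\end{proof}

The bilinear estimate needs no arithmetic information.

\begin{lem}\label{bilinear}
Let $F\in\mathcal{F}(N,\eta)$ and $U=N^{\eta/(4\beta+4)}$. There is a $\delta=\delta(\beta,\eta)>0$ such that for all complex numbers with $|u_{m}|,|v_{n}|\leq1$
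\[
\sum_{\substack{m,n>U\\ mn\leq N}}u_{m}v_{n}e(F(mn))\ll N^{1-\delta}.
\]
\end{lem}

\begin{proof}
We split the sum into $\mathcal{O}(\log^{2}N)$ ranges $m\sim M$, $n\sim L$ with $M,L\geq U$ and $ML\leq N$. We remove the condition $mn\leq\lfloor N\rfloor+1/2$ by Perron's formula on the line $\mathrm{Re}\,s=1/\log N$, truncated at height $N^{2}$. This costs a factor $\mathcal{O}(\log N)$ and an error $\mathcal{O}(1)$, and multiplies the coefficients by $m^{-s}$ and $n^{-s}$. Put $\theta=\eta/(2\beta+2)$. The ranges with $ML\leq N^{1-\theta}$ may be estimated trivially. So it suffices to bound
\[
\sigma=\frac{1}{ML}\bigg|\sum_{m\sim M}\sum_{n\sim L}u_{m}v_{n}e(F(mn))\bigg|
\]
by a negative power of $N$ when $N^{1-\theta}<ML\leq N$. By Cauchy's inequality
\begin{equation}\label{cauchy}
\sigma^{2}\ll\frac{1}{L^{2}}\sum_{n_{1},n_{2}\sim L}\bigg|\frac{1}{M}\sum_{m\sim M}e\big(F(mn_{1})-F(mn_{2})\big)\bigg|.
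\end{equation}

Let $\beta$ be non-integral. The pairs with $|n_{1}-n_{2}|\leq LN^{-\theta}$ contribute $\mathcal{O}(U^{-1}+N^{-\theta})$ to \eqref{cauchy}. For the other pairs the number $Z=|\xi||n_{1}^{\beta}-n_{2}^{\beta}|M^{\beta}$ satisfies
\[
N^{\eta/2}=N^{\eta-(\beta+1)\theta}\ll Z\ll N^{1/\eta},
\]
and for each fixed $\nu$ the $\nu$th derivative of the phase is $\asymp ZM^{-\nu}$ in absolute value. Since $U\leq M\leq N$, Lemma \ref{corput} applies with $\eta^{2}/(8\beta+8)$ in place of $\eta$. It saves a power of $M$, and hence a power of $N$.

Let $\beta=k$ be an integer. The phase in \eqref{cauchy} is a polynomial in $m$ in which $m^{k}$ has the coefficient $\alpha(n_{1}^{k}-n_{2}^{k})$. We apply H\"{o}lder's inequality and \eqref{w1}. The weights there do not depend on $n_{1},n_{2}$, so we may sum over these variables first. This gives
\[
\sigma^{2^{k+1}}\ll M^{-k}\sum_{|h_{1}|,\ldots,|h_{k}|\leq M}\bigg|\frac{1}{L}\sum_{n\sim L}e(k!\alpha h_{1}\cdots h_{k}n^{k})\bigg|^{2}.
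\]
The inner average is bounded, so the exponent $2$ may be replaced by $1$. By H\"{o}lder's inequality and \eqref{w2},
\[
\sigma^{4^{k}}\ll(ML)^{-k}\sum_{|h_{i}|\leq M}\ \sum_{|l_{i}|\leq L}\min\left(L,\|(k!)^{2}\alpha h_{1}\cdots h_{k}l_{1}\cdots l_{k-1}\|^{-1}\right).
\]
The terms in which the product of the variables vanishes contribute $\mathcal{O}(U^{-1})$. In the others each value $j\ll M^{k}L^{k-1}$ of the integer multiplying $\alpha$ occurs $\mathcal{O}(N^{\varepsilon})$ times. By \eqref{w3}, and \eqref{dirichlet} with $c=1$, we conclude that
\[
\sigma^{4^{k}}\ll N^{\varepsilon}\left(\frac{1}{U}+\frac{1}{q}+\frac{q}{(ML)^{k}}\right)\ll N^{\varepsilon}\left(U^{-1}+N^{-\eta/2}\right).\qedhere
\]
\end{proof}

\begin{lem}\label{group}
If $g$ and $h$ are admissible, then so is $g*h$. If $g$ is admissible and invertible, with $g^{-1}(n)\ll n^{\varepsilon}$, then $g^{-1}$ is admissible. In both cases the new saving depends only on $\beta$ and the given savings.
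\end{lem}

\begin{proof}
Let $F\in\mathcal{F}(N,\eta)$, and let $U$ be as in Lemma \ref{bilinear}. For any sequence $g$, write $g_{0}$ and $g_{1}$ for its restrictions to $n\leq U$ and $n>U$. For the first assertion we use
\begin{equation}\label{product}
g*h=g_{0}*h+h_{0}*g-g_{0}*h_{0}+g_{1}*h_{1}.
\end{equation}
For the second we put $h=g^{-1}$. Expanding $(h-h_{0})*(h-h_{0})*g$, we find that
\begin{equation}\label{vaughan}
h=2h_{0}-(h_{0}*h_{0})*g+h_{1}*(h_{1}*g).
\end{equation}
All sequences occurring here are $\ll n^{\varepsilon}$, uniformly in $U$. The terms on the right of \eqref{product} and \eqref{vaughan} are of three kinds.

The terms $g_{0}*h_{0}$ and $h_{0}$ are supported on $n\leq U^{2}\leq N^{1/2}$, and contribute $\mathcal{O}(N^{1/2+\varepsilon})$ to $S(\,\cdot\,;F,N)$.

The last term of each identity is the convolution of two sequences supported on $n>U$. By Lemma \ref{bilinear} it contributes $\mathcal{O}(N^{1-\delta(\beta,\eta)+\varepsilon})$.

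Each remaining term has the form $b*g'$, where $b$ is supported on $m\leq U^{2}$ and $g'$ is one of the given admissible sequences. Let $\delta'$ be the value of its saving at $\eta/2$. By \eqref{dilate}, and since $N/m\geq N^{1/2}$,
\[
S(b*g';F,N)=\sum_{m\leq U^{2}}b(m)S\left(g';F(m\,\cdot),\frac{N}{m}\right)
\ll N^{\varepsilon}\sum_{m\leq U^{2}}\left(\frac{N}{m}\right)^{1-\delta'}\ll N^{1-\delta'/2+\varepsilon}.
\]
This proves both assertions.
\end{proof}

By Lemmas \ref{brauer} and \ref{linear}, and at most $2C(d)$ applications of Lemma \ref{group}, the sequence $a$ is admissible with a saving that depends only on $d$ and $\beta$. That is, for every $\rho$ of dimension $d$,
\begin{equation}\label{key}
\sum_{n\leq N}a(n)e(F(n))\ll N^{1-\delta(d,\beta,\eta)}\qquad\textrm{for all }F\in\mathcal{F}(N,\eta).
\end{equation}

We can now finish the proof of the theorem. Let $x$ be large and put
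\[
\vartheta=\frac{d-1}{d+1},\qquad\beta=\frac{1}{d},\qquad\eta=\frac{1}{d+1},\qquad\delta_{0}=\delta(d,\beta,\eta).
\]
Note that
\begin{equation}\label{theta}
\vartheta=\frac{d-1}{2d}(1+\vartheta)=\frac{d-1}{d}-\frac{\vartheta}{d}.
\end{equation}
We apply Lemma \ref{voronoi} with $Y=x^{\vartheta+\kappa}$, where $\kappa=\min(\delta_{0}/4,1-\vartheta)$. By \eqref{theta} the error term is $\mathcal{O}(x^{\vartheta-\kappa/d+\varepsilon})$. Since $\vartheta\geq1/3$ and $(d-1)/(2d)\geq1/4$, the terms with $n\leq x^{1/4}$ contribute trivially
\[
\ll x^{\frac{d-1}{2d}\left(1+\frac{1}{4}\right)+\varepsilon}\leq x^{\vartheta-1/48+\varepsilon}.
\]

For $x^{1/4}\leq N\leq Y$ and $\xi=\pm d(x/Q)^{1/d}$ we have $N\leq x\leq N^{4}$, so that
\[
N^{2/d}\ll|\xi|N^{\beta}\ll N^{5/2}.
\]
Hence $\xi u^{\beta}$ belongs to $\mathcal{F}(N,\eta)$. Taking complex conjugates in \eqref{key}, we get
\[
\sum_{n\leq N}\overline{a(n)}e(\xi n^{\beta})\ll N^{1-\delta_{0}}\leq Nx^{-\delta_{0}/4}.
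\]
By partial summation and \eqref{theta}, the terms with $x^{1/4}<n\leq Y$ contribute
\[
\ll(xY)^{\frac{d-1}{2d}}x^{-\delta_{0}/4}\leq x^{\vartheta+\kappa/2-\delta_{0}/4}\leq x^{\vartheta-\kappa/2}.
\]
The theorem follows with any $\delta<\min(\kappa/d,1/48)$. \qed

\subsection{Corollary \ref{cor2}}

By Deligne and Serre \cite{DS}, $L(s,f)=L(s,\rho_{f})$ for a two-dimensional representation $\rho_{f}$, whose projective image is $A_{5}$. The representation $\sym^{m}\rho_{f}$ has dimension $m+1$. Its $L$-function is entire, by Hecke for $m=1$, by Gelbart and Jacquet \cite{GJ} for $m=2$, and by Kim and Shahidi \cite{KS} for $m=3$. So Theorem \ref{thm1} applies with $d=m+1$ and no main term. \qed

\subsection{Theorem \ref{thm3}}

This is \eqref{key} for non-integral $\beta$. The holomorphy of $L(s,\rho)$ was not used in its proof. \qed

\subsection{Theorem \ref{thm4}}

We prove the following by induction on $k\geq0$. There is a $0<\delta_{k}<1$, depending only on $d$ and $k$, such that
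\begin{equation}\label{induction}
\sum_{n\leq x}a(n)\phi(n)e(P(n))\ll q^{d+2}x^{1-\delta_{k}}
\end{equation}
for all $x,q\geq1$, all functions $\phi$ of period $q$ with $|\phi|\leq1$, and all real polynomials $P$ of degree at most $k$.

Let $k=0$. Let $\chi$ be a Dirichlet character modulo $q$, induced by the primitive character $\chi^{*}$. The series $\sum a(n)\chi(n)n^{-s}$ is $L(s,\rho\otimes\chi^{*})$ with the Euler factors at the primes dividing $q$ removed. This $L$-function is entire and has conductor $\ll q^{d}$. By the convexity bound (\cite{IK}, Section 5.2) the series is therefore
\[
\ll(q(1+|t|))^{d(1-\sigma)/2+\varepsilon}\qquad\textrm{for }s=\sigma+it,\quad 1/2\leq\sigma\leq1.
\]
Perron's formula, truncated at height $y^{1/(2d)}$ and shifted to the line $\sigma=1/2$, gives
\begin{equation}\label{character}
\sum_{n\leq y}a(n)\chi(n)\ll q^{d}y^{1-1/(4d)}.
\end{equation}
In \eqref{induction} write $n=n_{1}n_{2}$ with $n_{1}\mid q^{\infty}$ and $(n_{2},q)=1$. For fixed $n_{1}$, the function $\phi(n_{1}n_{2})$ is a linear combination of at most $q$ characters $\chi(n_{2})$, with coefficients of modulus at most $1$. Since
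\[
\sum_{n_{1}\mid q^{\infty}}|a(n_{1})|n_{1}^{-1+1/(4d)}\ll\prod_{p\mid q}(1-p^{-1/2})^{-1}\ll q,
\]
the estimate \eqref{character} yields \eqref{induction} with $\delta_{0}=1/(4d)$.

Now let $k\geq1$. Expanding $\phi$ in additive characters changes only the linear coefficient of $P$ and costs a factor of at most $q$, so we may assume that $\phi=1$. Take $\beta=k$ and $\eta=\delta_{k-1}/(2d+6)$. If $P\in\mathcal{F}(x,\eta)$, then \eqref{key} gives the required bound.

Otherwise the coefficient of $u^{k}$ in $P$ equals $b/q'+\zeta$, with integers $b$ and $1\leq q'\leq x^{\eta}$, and with $|\zeta|\leq x^{\eta-k}$. We remove the factor $e(\zeta n^{k})$ by partial summation, at the cost of a factor $\mathcal{O}(x^{\eta})$. We then apply the case $k-1$ of \eqref{induction} to the function $e(bn^{k}/q')$, which has period $q'$. The sum is
\[
\ll x^{(d+3)\eta}x^{1-\delta_{k-1}}=x^{1-\delta_{k-1}/2}.
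\]
This completes the induction, and the theorem is the case $q=1$ of \eqref{induction}. \qed

\end{document}
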